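\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Sharp Exponents for Embedded Disks Spanning Unknotted Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an unknotted curve in $\RR^3$ of length $L$ and thickness $r$ spans an embedded disk of area at most $C^{L/r}r^2$. This lowers the quadratic exponent of Hass, Lagarias and Thurston to the linear exponent of their lower bound. We also find the exponent in the corresponding problem for polygons. For unknotted polygons of length one with $n$ edges, both the area and the number of triangles needed in an embedded spanning disk are $\exp(n^{3/2+o(1)})$ in the worst case. In particular, the bound of $C^n$ triangles suggested by Hass, Snoeyink and Thurston is false.
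\end{abstract}

\section{Introduction}

The isoperimetric inequality $4\pi A\le L^2$ holds for a closed curve of length $L$ in $\RR^3$ if $A$ is the least area of a spanning disk that may cross itself. When the curve is unknotted it is natural to ask for an embedded disk. Hass, Lagarias and Thurston \cite{HLT} discovered that length then fails to control the area, and that control is restored by the \emph{thickness} $r$ of the curve, the supremum of the radii of its embedded normal tubes. They proved that some embedded spanning disk satisfies
\[
A\le C^{(L/r)^2}L^2 ,
\]
and they constructed curves with $L/r\to\infty$ for which every embedded spanning disk satisfies
\[
A\ge c^{L/r}L^2 .
\]
Here $C$ and $c$ are constants greater than one. Our first result closes this gap, up to the value of the constant.

\begin{theorem}\label{smooth}
There is a constant $C_0>1$ such that every unknotted closed $C^2$-curve in $\RR^3$ of length $L$ and thickness $r$ bounds a smooth embedded disk of area
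\[
A\le (C_0)^{L/r}r^2\le (C_0)^{L/r}L^2 .
\]
\end{theorem}

There is a similar gap for polygons. By a \emph{PL disk} we always mean an embedded disk made of flat triangles. It is shown in \cite{HLT} that an unknotted polygon with $n$ edges bounds a PL disk with at most $C^{n^2}$ triangles and area at most $C^{n^2}L^2$. Hass, Snoeyink and Thurston \cite{HST} found polygons that need $c^n$ triangles, and suggested that $C^n$ should suffice when the vertices are in general position. Suh \cite{Suh} improved the constant in the normal surface estimate behind the upper bounds. We know of no earlier improvement to any of these exponents.

For polygons neither of the known exponents is the true one.

\begin{theorem}\label{PLupper}
Let $\eps>0$ and let $n$ be sufficiently large. Every unknotted polygon in $\RR^3$ with at most $n$ edges and length $L$ bounds a PL disk with at most $\exp(n^{3/2+\eps})$ triangles and with area
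\[
A\le \exp(n^{3/2+\eps})\,L^2 .
\]
\end{theorem}

\begin{theorem}\label{PLlower}
Let $\eps>0$ and let $n$ be sufficiently large. There is an unknotted polygon of length one, with at most $n$ edges and with vertices in general position, for which every piecewise smooth embedded spanning disk has area
\[
A\ge \exp(n^{3/2-\eps}),
\]
and every spanning PL disk has at least $\exp(n^{3/2-\eps})$ triangles.
\end{theorem}

We do not know whether $n^{3/2\pm\eps}$ can be replaced by constant multiples of $n^{3/2}$.

The smooth bound of \cite{HLT} comes from inscribing a polygon with $O(L/r)$ edges and then using only the number of edges. Theorem~\ref{PLlower} shows that this route cannot reach Theorem~\ref{smooth}. We use in addition that the edges do not crowd together, which lets us fit the polygon into a graded cubical mesh of linear size. Such meshes are standard \cite{BEG}, and triangulations adapted to the geometry of a knot were used by Gromov and Guth \cite{GG}.

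Most of the paper concerns polygons. The exponent $3/2$ in Theorem~\ref{PLupper} comes from repeated use of Guth's polynomial partitioning theorem \cite{Guth}. Here we follow the lead of Aronov and Sharir \cite{AS}, who used it to cut $n$ lines into $n^{3/2+o(1)}$ pieces that admit a depth order. For Theorem~\ref{PLlower} we follow a braid by its inverse, as in \cite{HST}, but our braid has many strands and reuses each of its edges at many places and scales. The pattern of reuse was suggested by the constructions of long monotone paths in planar line arrangements \cite{Mat,BRSSS}.

The paper is arranged as follows. Theorem~\ref{smooth} is proved in \S\ref{s:thick}. In \S\ref{s:jumps} we rewrite a polygonal braid as a short product of simple braids, and in \S\ref{s:disk} we deduce Theorem~\ref{PLupper}. In \S\ref{s:stretch} we construct braids that stretch curves very fast, and in \S\ref{s:lower} we deduce Theorem~\ref{PLlower}. The last two sections use only the definition of a braid from the earlier ones. Subscripts on $O(\cdot)$ show what the implied constant depends on.

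\section{Upper bound: Area of a disk spanning a thick curve}\label{s:thick}

In this section we prove Theorem~\ref{smooth}. We quote two results from \cite{HLT}. The first rests on the normal surface estimates of \cite{HLP,HL}.

\begin{theorem}[{\cite[Theorem 2.2]{HLT}}]\label{normal}
There is a constant $C_1$ with the following property. If a convex polyhedron in $\RR^3$ is triangulated by $m$ straight tetrahedra, and an unknotted polygon lies in its interior and in the $1$-skeleton, then the polygon bounds a PL disk in the polyhedron with at most $(C_1)^m$ triangles.
\end{theorem}

\begin{lemma}[{\cite[proof of Theorem 3.1]{HLT}}]\label{inscribe}
Let $\gamma$ be a closed $C^2$-curve of length $L$ with an embedded normal tube of radius $1$. Let $P$ be an inscribed polygon with $\lfloor 32L\rfloor+1$ vertices equally spaced along $\gamma$. Then $P$ is embedded and has the knot type of $\gamma$. If $P$ bounds a PL disk of area $A$, then $\gamma$ bounds a smooth embedded disk of area $O(A)$.
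\end{lemma}

Our triangulations come from coarser decompositions. A \emph{partition} of a rectangular box is a covering of it by finitely many convex polyhedra inside it, called \emph{cells}, with disjoint interiors. Cells need not meet along whole facets. A \emph{face} is a two-dimensional intersection of two cells, or of a cell and a side of the box. The boundaries of the faces form a graph, the \emph{frame}, which contains every edge of every cell. Its \emph{vertices} are the points near which it is not a single straight segment.

\begin{lemma}\label{cone}
If the frame of a partition has $V$ vertices and no point lies in more than $k$ cells, then the box has a triangulation by $O(k^2V)$ straight tetrahedra whose $1$-skeleton contains the frame.
\end{lemma}

\begin{proof}
The faces have disjoint relative interiors and tile the boundary of each cell. Cone the boundary of each face, subdivided at the vertices of the frame, to the center of the face. Then cone the boundary of each cell to its center. A face receives one triangle for each vertex on its boundary, a vertex lies on $O(k^2)$ faces, and each of these triangles lies in at most two tetrahedra.
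\end{proof}

\begin{lemma}\label{octree}
Let $P$ be a polygon of length at most $L$, where $L\ge1$, and suppose that no ball of radius $1$ meets more than $k$ edges of $P$. Then $P$ lies in the interior and in the $1$-skeleton of a cube of side at most $4L$ triangulated by $O_k(L)$ straight tetrahedra.
\end{lemma}

\begin{proof}
Choose $J$ with $2L\le 2^J<4L$. Take a cube of side $2^J$ with $P$ in its interior, placed so that the planes of its unit grid miss the vertices of $P$. As long as some cube of side greater than $1$ meets $P$, divide it into eight equal cubes.

The polygon is a union of at most $2^{-j}L+1$ arcs of length less than $2^j$, and each such arc meets at most eight grid cubes of side $2^j$. So the number of divisions is at most
\[
\sum_{j=1}^{J}8\,(2^{-j}L+1)=O(L).
\]
We obtain $O(L)$ cubes, and those that meet $P$ have side $1$.

For each edge of $P$ choose two planes that contain it, and cut every unit cube meeting that edge along these planes. The frame of the resulting partition contains $P$. A cut cube meets $O_k(1)$ cells, each with $O_k(1)$ facets, so it contains $O_k(1)$ vertices of the frame. Every other vertex is a corner of a cube, since two edges of dyadic cubes cannot cross at a point interior to both. Each point lies in $O_k(1)$ cells, and Lemma~\ref{cone} applies.
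\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
Rescale so that $r=2$. The curvature is then at most $1/2$, so $L\ge4\pi$. Let $P$ be the polygon of Lemma~\ref{inscribe}. Its vertices cut the curve into arcs with lengths between $1/33$ and $1/32$. The normal tubes of radius $1$ about these arcs have disjoint interiors and volume at least $\pi/33$ each. If an edge of $P$ meets a ball of radius $1$, the corresponding tube lies in the concentric ball of radius $3$. Hence no ball of radius $1$ meets more than $36\cdot33$ edges.

By Lemma~\ref{octree} and Theorem~\ref{normal}, $P$ bounds a PL disk with $\exp(O(L))$ triangles, each of area $O(L^2)$. By Lemma~\ref{inscribe} the curve bounds a smooth embedded disk of area $\exp(O(L))$. Scaling back gives the theorem.
\end{proof}

\section{Upper bound: Complexity of a polygonal braid}\label{s:jumps}

In this section we show that a braid with few edges is much simpler than its diagram suggests.

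Use coordinates $(x,y,t)$, and call $t$ time or height. A \emph{braid} is a finite union of disjoint graphs of piecewise linear maps $[t_0,t_1]\to\RR^2$. The graphs are its \emph{strands}, their segments are its \emph{sticks}, and the points where two sticks meet are its \emph{bends}.

A \emph{crossing} is a pair of points of the braid with the same $x$ and $t$. If there is no crossing at either end, we number the endpoints by increasing $x$, and the braid represents an element of the Artin braid group. A \emph{jump} is an element in which one strand moves past a block of consecutive strands, passing in front of all of them or behind all of them.

\begin{theorem}\label{jumps}
A braid with $n$ sticks and no crossing at either end is a product of $O_\eps(n^{3/2+\eps})$ jumps, for every $\eps>0$.
\end{theorem}

The idea is to maintain an ordering of the strands that is compatible with every crossing and seldom changes. The ordering comes from the following theorem.

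\begin{theorem}[Guth \cite{Guth}]\label{guth}
There is a constant $C_2\geq 1$ such that for any $m$ lines in $\RR^3$ and any $d\ge1$ there is a nonzero polynomial $f$ of degree at most $d$ for which each component of $\{f\ne0\}$ meets at most $C_2m/d^2$ of the lines.
\end{theorem}

Suppose that the strands are totally ordered at a time when there is no crossing. A \emph{move} changes the order by taking one strand past a block of consecutive strands, all of which have smaller $x$-coordinate than it, or all of which have larger $x$-coordinate. The reverse of a move is a move. Any ordering of $m$ consecutive strands can be reached from their ordering by $x$ in at most $m$ moves: take the strands by increasing $x$, and insert each in its place among those already taken.

\begin{lemma}\label{orders}
Suppose that the strands of a braid carry an order that is the ordering by $x$ at both ends and changes only by $N$ moves. Suppose also that at every crossing the strand with smaller $y$ comes earlier. Then the braid is a product of $N$ jumps.
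\end{lemma}

\begin{proof}
Represent the order by continuous functions $\rho_p(t)$, one for each strand $p$, that pass each other only as the moves dictate, in short time intervals free of crossings. Deform $(x_p,y_p)$ linearly to $(x_p,\rho_p)$. No strands collide, since $y_p-y_q$ and $\rho_p-\rho_q$ have the same sign whenever $x_p=x_q$. So the element of the braid group is unchanged.

At both ends $x$ and $\rho$ now order the points alike, as does $x\cos\theta+\rho\sin\theta$ for $0\le\theta\le\pi/2$. We may therefore read the same element from the projection to the $(\rho,t)$-plane. In that projection each move is a jump.
\end{proof}

We also need a standard fact of elimination theory. If $F$ is a nonzero real polynomial and $y$ is one of its variables, let $\Delta_yF$ be the leading coefficient of $F$ in $y$ times the discriminant in $y$ of the squarefree part of $F$. (If $F$ does not involve $y$, put $\Delta_yF=F$.) This is a nonzero polynomial in the other variables, of degree $O((\deg F)^2)$. Near any point where it does not vanish, the real roots of $F$ in $y$ are finitely many analytic functions with distinct values. Step 3 below uses this to build a nested version of the cylindrical decomposition described in \cite[Chapter 5]{BPR}.

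\begin{proof}[Proof of Theorem~\ref{jumps}]
Fix an integer $h\ge1$ and put $d=\lceil n^{1/(2h)}\rceil$. We find an order as in Lemma~\ref{orders} with
\[
N=O_h(nd^{h+3})=O_h\bigl(n^{3/2+3/(2h)}\bigr).
\]
Perturb the braid so that its crossings are transverse double points of the $(x,t)$-projection, interior to sticks and at distinct times. We may also assume that one can pick a point on each stick so that the $3n$ coordinates of these points are algebraically independent. A nonzero polynomial of degree at most $d$ vanishes at fewer than $\binom{d+3}{3}$ of these points, so it vanishes identically on only $O(d^3)$ sticks.

\medskip\noindent\emph{Step 1: A tree of regions.}
We build a rooted tree of depth $h$ with an open region $U_\nu$ for each node $\nu$. The region of the root is $\RR^3$. Let $m_\nu$ be the number of sticks that meet $U_\nu$. If $\nu$ is \emph{internal}, meaning of depth less than $h$, apply Theorem~\ref{guth} to the lines of these sticks to get a polynomial $f_\nu$. The regions of the children of $\nu$ are the nonempty intersections of $U_\nu$ with the components of $\{f_\nu\ne0\}$.

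Each leaf has $m_\nu\le n(C_2/d^2)^h=O_h(1)$. Any line meets at most $(d+1)^j$ regions of depth $j$, so
\begin{equation}\label{incidences}
\sum_{\nu\text{ internal}}m_\nu=O_h(nd^{h-1}),\qquad
\sum_{\nu\text{ leaf}}m_\nu=O_h(nd^{h}).
\end{equation}

\medskip\noindent\emph{Step 2: Most crossings are split.}
Call a crossing \emph{split} if its two points lie in two different regions of the same depth. If a crossing is not split, then either both its points lie in one leaf region, or both lie in an internal region $U_\nu$ and $f_\nu$ vanishes at one of them.

There are at most $\sum_{\rm leaves}m_\nu^2=O_h(nd^h)$ crossings of the first kind. For the second kind, fix $\nu$. Each of the $O(d^3)$ sticks on which $f_\nu$ vanishes identically has at most $m_\nu$ crossings in $U_\nu$. Every other stick contains at most $d$ zeros of $f_\nu$, each belonging to at most one crossing. So $\nu$ accounts for $O(d^3m_\nu)$ crossings. In all, $O_h(nd^{h+2})$ crossings are not split.

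This bound and (\ref{incidences}) survive a further small perturbation of the braid with the regions held fixed. Indeed, split crossings remain split, and (\ref{incidences}) holds for any $n$ segments.

\medskip\noindent\emph{Step 3: The order.}
For an internal node $\nu$ put
\[
F_\nu=\prod_\mu f_\mu,\qquad G_\nu(x,t)=\prod_\mu\Delta_yF_\mu,\qquad H_\nu(t)=\prod_\mu\Delta_xG_\mu ,
\]
where $\mu$ runs over $\nu$ and its ancestors. The degrees are $O_h(d)$, $O_h(d^2)$ and $O_h(d^4)$. A time is \emph{critical} if it is a root of some $H_\nu$.

At a noncritical time we divide the level plane into nested open \emph{tiles}. The whole plane is a tile belonging to the root. A tile belonging to an internal node $\nu$ is cut by the lines $G_\nu=0$ into \emph{columns}, which we order by increasing $x$. Each column is cut by the curve $F_\nu=0$ into smaller tiles, which we order by increasing $y$. Each of the three polynomials of a node divides the corresponding polynomial of its children. So, by induction, each new tile has the form
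\[
\{(x,y):\ x_1<x<x_2,\ \ y_1(x)<y<y_2(x)\},
\]
where the $x_i$ are consecutive roots of $G_\nu$ and the $y_i$ are consecutive roots of $F_\nu$, with infinite values allowed. It is connected and $f_\nu$ has no zero in it. Hence it lies in the region of one child of $\nu$, and we say that it belongs to that child.

This orders the leaf tiles lexicographically. Order the strands by their leaf tiles, and within a leaf tile by $x$. The strands in any tile or column are consecutive in this order.

The \emph{column wall} of $\nu$ is $\{G_\nu=0,\ H_\nu\ne0\}$, and its \emph{row wall} is $\{F_\nu=0,\ G_\nu H_\nu\ne0\}$. Walls are smooth semialgebraic surfaces. The intersection of a wall with a level plane has dimension at most one, and so does the intersection of a row wall with a column wall. Translate each strand by its own small generic horizontal vector. The strands then meet the walls transversally, at finitely many interior points of sticks, and never meet a row wall and a column wall at the same point. Moreover the critical times, the times of crossings, and the times at which different strands meet walls are all distinct. Between these times the order is constant.

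\medskip\noindent\emph{Step 4: Counting moves.}
Passing to and from the ordering by $x$ near the two ends takes at most $2n$ moves. Three kinds of event remain.

\emph{Crossings.} If the two strands lie in different leaf tiles, consider the smallest tile containing both. They have equal $x$, so they lie in the same column of it. The one with smaller $y$ therefore comes earlier, as required, and the order does not change. If they lie in the same leaf tile, the crossing is not split. They are then neighbors in the order, and they change places. Make this move just before or just after the crossing, whichever gives the required order at the crossing. These events cost $O_h(nd^{h+2})$ moves.

\emph{Critical times.} At a critical time $\tau$, carry out the subdivision but stop at any tile whose node has $H_\nu(\tau)=0$. The resulting tiles vary continuously near $\tau$, and each strand stays inside one of them. So the order changes only within the tiles where we stopped. If such a tile holds $m$ strands, we pass from the old order to the new one in $2m$ moves, by way of the ordering by $x$. Each node $\nu$ thus accounts for at most $2m_\nu\deg H_\nu$ moves in all. By (\ref{incidences}) these events cost $O_h(nd^{h+3})$ moves.

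\emph{Walls.} Suppose that a strand $p$ changes leaf tile at a noncritical time. Let $\nu$ be the node of the smallest tile containing $p$ both before and after. Only the position of $p$ in the order changes, and we claim that two moves suffice.

If $p$ changes column in this tile, it crosses the common boundary line of two adjacent columns. In the order it passes a block of strands of the old column and then a block of strands of the new one. Each block lies on one side of the line, so these are two moves.

Otherwise $p$ crosses the row wall of $\nu$, going from a tile $B^-$ to an adjacent tile $B^+$ of the same column. By symmetry suppose that $B^+$ precedes $B^-$. As $p$ is on no column wall, the roots of every $F_\mu$ stay apart near $p$. So just before the event, every tile inside $B^-$ that contains $p$ has this wall as its lower boundary, and is first in its column. Hence all strands of $B^-$ that precede $p$ have smaller $x$ than $p$. Likewise, just after the event, all strands of $B^+$ that follow $p$ have larger $x$ than $p$. These are exactly the two blocks that $p$ passes, and the claim follows.

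The node $\nu$ accounts for at most $m_\nu\deg(F_\nu G_\nu)$ such events, so they cost $O_h(nd^{h+1})$ moves. Adding the costs and applying Lemma~\ref{orders}, with $h$ large, proves the theorem.
\end{proof}

\section{Upper bound: Triangles in a disk spanning a polygon}\label{s:disk}

In this section we prove Theorem~\ref{PLupper}. We do not look for a small triangulation containing the given polygon; compare Chazelle's quadratic lower bound for convex partitions \cite{Ch}. Instead we find a disk for an isotopic polygon, carry it back while controlling only its level sections, and then straighten it. One lemma serves each of these steps.

The \emph{plat closure} of a braid on $k$ strands, with $k$ even, is formed by joining endpoints $2i-1$ and $2i$ by a cap, for every $i$ and at both ends.

\begin{lemma}\label{model}
Let $\beta$ be a product of at most $N$ jumps on $k\le N$ strands. Its plat closure is represented by a polygon $Q$ lying in the interior and in the $1$-skeleton of a box triangulated by $O(N\log N)$ straight tetrahedra. A level plane separates the lower caps of $Q$ from its jumps and upper caps.
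\end{lemma}

\begin{proof}
Take the least $J$ with $2^J>k+N$. Between jumps, let the strands run parallel to the $t$-axis in the plane $y=0$. Each jump takes a strand to a value of $x$ not used before. Relabeling these values in order, we may take them to be integers strictly between $0$ and $2^J$.

Realize each jump and each cap by an \emph{arch} in a level plane of its own. An arch consists of two \emph{legs} parallel to the $y$-axis, running from $y=0$ to $y=\pm(J+1)$, joined there by a segment parallel to the $x$-axis. The sign records whether the jump passes in front or behind. This defines $Q$.

Take the box $0\le x\le2^J$, $|y|\le J+2$, over a long interval of time, and cut it into layers along the planes where $y$ is an integer. Leave the two outer layers whole. For $0\le j\le J$, cut each of the two layers $j\le|y|\le j+1$ into \emph{strips} $a2^j\le x\le(a+1)2^j$. Cut each strip at the height of every leg that meets it. Finally, cut the piece directly above each leg along the plane $x=\text{const}$ through the leg. The frame of this partition contains $Q$.

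Each layer has $O(N)$ cells, since it has $O(N)$ strips and a leg meets at most two of them. A vertex of the frame is either a corner of a cell, or a point where an edge parallel to the $x$-axis crosses an edge of an adjacent layer parallel to the $t$-axis. An edge of the first kind overlaps at most two strips of the adjacent layer, and a strip has $O(1)$ edges of the second kind at any height. So there are $O(N)$ vertices per layer, and $O(N\log N)$ in all. A point lies in at most eight cells, and Lemma~\ref{cone} applies.
\end{proof}

A \emph{curve system} in a plane with marked points is a finite union of disjoint polygonal simple closed curves and arcs, the ends of the arcs being exactly the marked points. A curve system can be slid along a braid from one level to another. The result is well defined up to isotopy fixing the marked points.

\begin{lemma}\label{slide}
A product of $N$ jumps on $k$ strands carries a curve system with $s$ segments to one isotopic to a system with at most $(k+1)^{N+1}s$ segments.
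\end{lemma}

\begin{proof}
Any set of $k$ points with distinct $x$-coordinates is taken to any other by a map
\begin{equation}\label{standard}
(x,y)\longmapsto(\phi(x),\,y+\psi(x)),
\end{equation}
where $\phi$ is increasing and $\phi,\psi$ are piecewise linear with breaks only at the $k$ points. This map realizes the trivial braid and multiplies the number of segments by at most $k+1$. Before each jump, use such a map to put the jumping point on the line $y=1$ or $y=-1$ and the others on $y=0$. The jump is then realized by a linear shear $(x,y)\mapsto(x+ay,y)$, which adds no segments. One more map (\ref{standard}) reaches the final positions.
\end{proof}

The next lemma is a variant of the usual straightening of a normal surface.

\begin{lemma}\label{straighten}
Let a box be partitioned into $m$ cells. Let $P$ be a polygon that misses the frame, meets each face in at most one point, and meets each cell either not at all or in two segments joining an interior point to the boundary. Suppose that $P$ bounds a PL disk $D$ in the interior of the box, in general position with respect to the partition, that meets the frame in $W$ points. Then $P$ bounds a PL disk with $(m+W)^{O(1)}$ triangles.
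\end{lemma}

\begin{proof}
The disk meets each face in arcs and closed curves, and we ignore the closed curves. The arcs in the faces of a cell $\sigma$, together with $P\cap\sigma$, form disjoint simple closed curves, the \emph{circuits} of $\sigma$. All the arcs and $P$ form a graph on $D$. Let $G$ be its component containing $P$.

Since $G$ is connected, each component of $D\setminus G$ is an open disk. Near its boundary such a disk lies in one cell, and it is attached along a circuit of that cell. For each cell, each of its circuits lying in $G$ occurs exactly once in this way. It therefore suffices to redraw the arcs of $G$ disjointly in their faces, with the same ends, and to span the redrawn circuits by disjoint disks in their cells. The union will be an embedded surface homeomorphic to $D$ with boundary $P$.

One construction does both jobs. Let $\sigma$ be a face or a cell. Choose a center $o$ in its relative interior; if $P$ meets $\sigma$, take the point named in the hypothesis. Write $\lambda E$ for the image of a set $E$ under the homothety with center $o$ and ratio $\lambda$. For an arc or disk $E$, respectively, in $\partial\sigma$, and for $0<\lambda<1$, put
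\[
E^\lambda=\lambda E\ \cup\bigcup_{\lambda\le\mu\le1}\mu\,\partial E .
\]
This is an arc or disk with the same boundary as $E$. Given a family of sets $E$ that are pairwise disjoint or strictly nested, assign smaller ratios to larger sets. The sets $E^\lambda$ are then disjoint. They also miss the cone from $o$ over any subset of $\partial\sigma$ that misses every $E$.

In a face, replace the arc that ends on $P$, if there is one, by a straight segment. Replace each other arc by $E^\lambda$, where $E$ is the boundary arc with the same ends that misses this segment. In a cell, span the circuit containing $P\cap\sigma$, if there is one, by the cone from $o$ over its part in $\partial\sigma$. Span each other circuit by $E^\lambda$, where $E$ is the disk it bounds in $\partial\sigma$ that misses this cone. Where $P$ misses $\sigma$, choose the sets $E$ to miss a fixed generic boundary point instead.

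The frame has $m^{O(1)}$ edges, so all this takes $(m+W)^{O(1)}$ triangles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{PLupper}]
Let $P$ be the given polygon. Choose coordinates so that its vertices have distinct heights and distinct $x$-coordinates, and so that the line through each vertex parallel to the $t$-axis meets $P$ only there. Choose $t_0,t_1$ so that $P$ lies in $t_0<t<t_1$.

\medskip\noindent\emph{Step 1: Plat position.}
For each local maximum $v$ of the height take a point $v'$ directly above it and above level $t_1$. For each local minimum take a point directly below it and below level $t_0$. Enclose the segments $vv'$ in the interiors of thin boxes with disjoint projections to the $x$-axis. Each box is a cone on its boundary both from $v$ and from $v'$. Mapping the first cone to the second gives a PL homeomorphism of $\RR^3$ with $O(n)$ linear pieces, equal to the identity outside the boxes.

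The image $P_1$ of $P$ has at most $3n$ edges. It is the plat closure of a braid $\beta$ over $[t_0,t_1]$ with $k\le n$ strands. After a slight rotation about the $t$-axis, $\beta$ has $O(n^2)$ crossings, none at its ends or at the height of a bend. By Theorem~\ref{jumps} there is a number $N\ge n$ with $N=O_\eps(n^{3/2+\eps/2})$ such that $\beta$, and each initial part of $\beta$ not ending at a crossing, is a product of at most $N$ jumps.

\medskip\noindent\emph{Step 2: A disk with controlled sections.}
By Lemma~\ref{model} and Theorem~\ref{normal}, the polygon $Q$ for $\beta$ bounds a PL disk with $\exp(O(N\log N))$ triangles. Take a generic level just above the lower caps of $Q$. Since $Q$ and $P_1$ are plat closures of the same element of the braid group, a PL homeomorphism $(\RR^3,Q)\to(\RR^3,P_1)$ takes this level to level $t_0$ by a map of the form (\ref{standard}). Thus $P_1$ bounds a PL disk $D$ meeting level $t_0$ transversally in a curve system $\Gamma$ with $\exp(O(N\log N))$ segments.

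The pair $(\RR^3,P_1)$ is a product over an interval slightly larger than $[t_0,t_1]$. Stretch a thin collar above level $t_0$ along this product structure until it reaches level $t_1$. Now $D$ meets every level in $[t_0,t_1]$ transversally, in a system obtained by sliding $\Gamma$ along $\beta$.

Mark the levels $t_0$ and $t_1$, the heights of the bends, and a level just before and just after each crossing. There are $O(n^2)$ marked levels. By Lemma~\ref{slide}, the section of $D$ at each is isotopic to a system with $\exp(O(N\log N))$ segments. Carry out these isotopies in disjoint neighborhoods of the marked levels, keeping $P_1$ fixed. We have no bound on the complexity of $D$ between the marked levels, and we need none.

\medskip\noindent\emph{Step 3: Straightening.}
Take a box with $D$ in its interior and cut it at the marked levels. Between two consecutive marked levels the strands are straight, and some linear function $\ell(x,y)$ takes distinct values on them at every time. (Take $\ell=x$, except in the short intervals around crossings, where a generic $\ell$ will do.) For each two strands that are neighbors in the ordering by $\ell$, cut the slab along the plane on which $\ell$ equals, at each time, the mean of its values on the two strands. These planes do not meet within the slab, and each resulting cell contains one strand. Above $t_1$ and below $t_0$, separate the caps by planes $x=\text{const}$.

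This partition has $O(n^3)$ cells, and $P_1$ meets it as Lemma~\ref{straighten} requires. Away from the boundary of the box, the frame lies in the marked levels, on at most $2k$ lines in each. So after a small perturbation $D$ meets the frame in $\exp(O(N\log N))$ points. By Lemma~\ref{straighten}, $P_1$ bounds a PL disk with $\exp(O(N\log N))$ triangles. Undoing Step 1 multiplies this number by $n^{O(1)}$ and gives a disk for $P$.

Finally, $P$ lies in a cube of side $L$. A product of three piecewise linear homeomorphisms of the line, each with two breaks, fixes this cube and compresses the disk into the concentric cube of side $2L$. The new disk still has $\exp(O(N\log N))$ triangles, and each has area $O(L^2)$. Since $N\log N=o(n^{3/2+\eps})$, the theorem follows.
\end{proof}

\noindent{\bf Remark.} Step 1 and Lemma~\ref{model} do not use unknottedness. They show that every knot with $n$ edges is isotopic to a polygon in the $1$-skeleton of a box triangulated by $O_\eps(n^{3/2+\eps})$ tetrahedra.

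\section{Lower bound: Braids with large stretch}\label{s:stretch}

In this section we construct the braids used in Theorem~\ref{PLlower}.

Add a point at infinity to each level plane of a braid, and regard it as a sphere punctured by the strands. A \emph{curve} now means a simple closed curve, and $i(u,v)$ denotes geometric intersection number. If $u$ and $v$ lie at different levels, we compute $i(u,v)$ after sliding them along the braid to a common level. Adding strands that miss $u$ and $v$ cannot decrease $i(u,v)$, because filling in punctures only allows more isotopies.

A \emph{chord} is a straight segment in a level plane that joins two strands and meets no other. For a chord $a$, or any embedded arc joining two punctures, let $\hat a$ be the boundary of a thin neighborhood of it. The \emph{stretch} $w(\beta)$ of a braid $\beta$ is the maximum of $i(\hat a,\hat b)$ over chords $a$ at the bottom and $b$ at the top. A sufficiently small perturbation does not decrease it. The \emph{directions} of a braid are those of its sticks. A braid is \emph{straight} if it has no bends.

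\begin{theorem}\label{stretch}
For every $\eps>0$ and all sufficiently large $n$ there is a straight braid with at most $n$ strands and stretch at least $\exp(n^{3/2-\eps})$.
\end{theorem}

The idea is to place $N$ tiny copies of a straight braid so that they share their lines. This multiplies the number of lines by only about $N^{2/3}$. With $O(N)$ further sticks we connect the copies in series, so that their stretches multiply. We then remove the bends and repeat. We begin with some estimates for intersection numbers.

\begin{lemma}\label{twist}
Let $u,v,c$ be curves on a sphere with at least four punctures.

\noindent(1) If $T$ is a Dehn twist about $c$, of either sign, then
\[
\max\{i(u,v),\,i(Tu,v)\}\ge\tfrac12\,i(u,c)\,i(c,v).
\]
(2) If $c$ surrounds two punctures and $\sigma$ is the half twist exchanging them inside $c$, then
\[
\max\{i(\sigma u,v),\,i(\sigma^{-1}u,v)\}\ge\tfrac12\,i(u,v).
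\]
(3) If $u$ and $v$ surround pairs of punctures with exactly one puncture in common, then $i(u,v)\ge2$.
\end{lemma}

\begin{proof}
Part (1) follows from the standard inequality
\[
|\,i(Tu,v)-i(u,c)\,i(c,v)\,|\le i(u,v),
\]
see \cite[Proposition 3.4]{FM}.

For (2), let $M$ be the maximum and put $u'=\sigma^{-1}u$. Since $\sigma^2$ is a Dehn twist, (1) gives $\frac12i(u',c)\,i(c,v)\le M$. Put $u',v,c$ pairwise in minimal position. Inside $c$ the curve $u'$ consists of parallel arcs separating the two punctures. We can therefore represent $\sigma$ by a half turn of this disk that preserves the set of arcs, tapered to the identity across a thin collar of $c$. It changes $u'$ only in the collar, where each of the $i(c,v)$ arcs of $v$ gains $\frac12i(u',c)$ intersections. Hence
\[
i(u,v)\le i(u',v)+\tfrac12\,i(u',c)\,i(c,v)\le2M .
\]

In (3), each side of $u$ shares a puncture with each side of $v$. So the curves must meet, and on a sphere they cross an even number of times.
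\end{proof}

\begin{lemma}\label{unbend}
If a braid has $n$ sticks, $m$ bends, $s$ directions and stretch $w>0$, then there is a straight braid with $n$ strands, at most $3s$ directions, and stretch at least $2^{-m}w$.
\end{lemma}

\begin{proof}
Let the chords $a,b$ realize the stretch. A strand is determined by its initial point, the directions of its sticks and the heights of its bends, and we perturb these data. Number the sticks along each strand. Put two sticks in the same class if they are parallel and their numbers agree modulo $3$. Perturb the direction of each class so that the classes have distinct directions, no three coplanar. Then perturb the initial points and heights generically.

Extend each stick to a line. We claim that two of these lines meet only if they come from consecutive sticks of a strand. For different strands this follows from the choice of initial points. Along one strand let stick $l$ have direction vector $v_l$, of height $1$, and duration $\tau_l$. For $j\ge i+2$, lines $i$ and $j$ meet only if $\sum_{i<l<j}\tau_lv_l$ lies in the span of $v_i$ and $v_j$. Some $l$ in this range differs from both $i$ and $j$ modulo $3$, and its $v_l$ lies outside the span. So the condition fails for generic durations. Generically the lines also miss the interiors of $a$ and $b$.

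Within the slab of the braid, the lines thus have exactly $m$ double points, one at each bend. At each double point, reconnect the lower half of each line to the upper half of the other, and pull the two resulting arcs apart in their common plane. This gives the original braid with additional strands, so $i(\hat a,\hat b)\ge w$.

We may instead push one line slightly to either side of the other at a double point. These two alternatives differ from the reconnection by a half twist and its inverse. By Lemma~\ref{twist}(2), one of them keeps at least half of $i(\hat a,\hat b)$. Make such a choice at each double point in turn. All the choices can be realized together by small translations of the lines: proceed along each original strand, putting each line on the chosen side of the previous one.
\end{proof}

\begin{lemma}\label{series}
Let $\beta$ be a straight braid with $k$ strands, $s$ directions and stretch $w>0$. Let $X\subset\RR^3$ be a set of $N$ points with distinct heights that, for each of these directions, can be covered by $M$ lines in that direction. Then there is a braid with at most $kM+22N$ sticks, $22N$ bends and $s+18$ directions whose stretch is at least $(w/2)^N$.
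\end{lemma}

\begin{proof}
Scale and translate $\beta$ to lie over $[1,2]$, and let the chords $a,b$ realize its stretch. Extend its strands to lines. After small translations these lines are disjoint. Choose points $q^-$ at height $0$ and $q^+$ at height $3$, each collinear with no two points of the lines at its height.

\medskip\noindent\emph{The copies.}
List $X$ as $p_1,\dots,p_N$ by increasing height. For small $\delta>0$, take the lines $p_j+\delta\ell$, where $\ell$ runs over the lines of $\beta$. At most $kM$ of them are distinct.

Distinct ones are disjoint. Indeed, let $\ell,\ell'$ pass through points $z,z'$ with directions $v,v'$. Then $p_j+\delta\ell$ meets $p_l+\delta\ell'$ only if $p_j-p_l+\delta(z-z')$ lies in the span of $v$ and $v'$. If $\ell\ne\ell'$, then $z-z'$ is outside this span, and at most one value of $\delta$ is excluded. If $\ell=\ell'$, the two lines are parallel, and meet only if they coincide.

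In a neighborhood of $p_j$ that does not depend on $\delta$, only the $k$ lines $p_j+\delta\ell$ appear. So $a_j=p_j+\delta a$ and $b_j=p_j+\delta b$ are chords.

\medskip\noindent\emph{A connecting strand.}
Add one strand $\mu$ through the $2N$ points $q_j^\pm=p_j+\delta q^\pm$, as follows. Choose three independent upward directions, so nearly horizontal that the open cone they span contains the vector from each of these points to the next in height. Join each point to the next by three sticks, one in each direction, in a fixed order. The positions of the two intermediate bends depend on the three directions by a local diffeomorphism. So for generic directions $\mu$ misses all the lines and all the chords $a_j,b_j$. It has fewer than $6N$ sticks.

For $j<N$, choose a strand at one end of $b_j$ and a different strand at one end of $a_{j+1}$. Let $e_j$ be the chord from $q_j^+$ to the first, and let $e_j'$ be the chord from $q_{j+1}^-$ to the second. Denote by $c_1,\dots,c_{4N-2}$ the curves
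\[
\hat a_1,\ \hat b_1,\ \hat e_1,\ \hat e_1',\ \hat a_2,\ \hat b_2,\ \dots,\ \hat a_N,\ \hat b_N ,
\]
which are listed by increasing height. We have $i(\hat a_j,\hat b_j)\ge w$, since between these levels the braid is a copy of $\beta$ with added strands. All other consecutive pairs have intersection number at least $2$, by Lemma~\ref{twist}(3). Keep only the part of the braid between $a_1$ and $b_N$.

\medskip\noindent\emph{The twists.}
At any intermediate chord of the list we can insert a Dehn twist about the corresponding curve. Take a strand other than $\mu$ at one end of the chord. In a very short time, let it run around a thin triangle enclosing only the other end, and then rejoin its line. This adds four sticks and four bends. Up to translation there are only five kinds of chord in the list, as $e_j'$ has two possible forms and the $e_j$ can all be chosen alike. Using translates of five fixed detours, we add at most $15$ directions. So the counts in the lemma hold whichever twists we insert.

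Put $u_1=c_1$. For $1<l<4N-2$, decide in turn whether to twist about $c_l$, and let $u_l$ be the resulting image of $u_{l-1}$. By Lemma~\ref{twist}(1) we can decide so that
\[
i(u_l,c_{l+1})\ge i(u_{l-1},c_l)\cdot\tfrac12\,i(c_l,c_{l+1}).
\]
Multiplying these inequalities gives $i(\hat a_1,\hat b_N)\ge(w/2)^N$ in the final braid.
\end{proof}

We cannot take $X$ to be an integer grid, because we have no control over the denominators of the directions. Only their number is bounded, and this is enough.

\begin{lemma}\label{grid}
Let $\eps>0$ and $N\ge1$. Arbitrarily close to any $s$ nonhorizontal directions there are $s$ directions for which some set of $N$ points with distinct heights can be covered by $O_{s,\eps}(N^{2/3+\eps})$ lines in each direction.
\end{lemma}

\begin{proof}
Perturb the directions to $(\xi_{2i-1},\xi_{2i},1)$, $1\le i\le s$, with $\xi_1,\dots,\xi_{2s}$ algebraically independent. Fix an integer $g>1/\eps$, and put $m=g^{2s}$ and $B=\lceil N^{1/(3m)}\rceil$. Let $\Lambda\subset\RR$ be the set of polynomials in the $\xi_j$ of degree less than $g$ in each variable and with coefficients in $\{0,\dots,B-1\}$. Then $|\Lambda^3|=B^{3m}\ge N$.

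The line through $(x,y,t)\in\Lambda^3$ in the $i$th direction is determined by $x-\xi_{2i-1}t$ and $y-\xi_{2i}t$. Each of these is a combination of a fixed set of $m(1+1/g)$ monomials, with integer coefficients of absolute value less than $B$. So there are at most
\[
(2B)^{2m(1+1/g)}=O_{s,\eps}(N^{2/3+\eps})
\]
such lines. Take any $N$ points of $\Lambda^3$. To make their heights distinct, apply a generic linear map close to the identity to both the points and the directions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stretch}]
Call $\alpha\ge0$ \emph{attainable} if there are straight braids $\beta_k$, $k=1,2,\dots$, with $O(k)$ strands and a bounded number of directions, such that
\[
k^{-\alpha}\log w(\beta_k)\longrightarrow\infty .
\]
In this proof the implied constants may depend on the sequence.

The exponent $0$ is attainable. Start with the ends of the chord $a$ from $(0,0)$ to $(k+1,0)$, the points $(j,(-1)^{j+1})$ for $1\le j\le k$, and the points $(-1,0)$ and $(k+2,0)$. Keep the last two fixed. For $0\le j\le k+1$, move the point with $x=j$ for unit time with velocity $(0,2(-1)^j)$. This uses three directions, and carries $a$ to the zigzag with corners $(j,2(-1)^j)$. The zigzag crosses the top chord $b$ between the fixed points $k+1$ times, and each triangle between the two arcs contains a puncture. Their surrounding curves form no bigon, so $i(\hat a,\hat b)=4(k+1)$.

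Now fix $\eta>0$ and suppose that $\alpha$ is attainable. Apply Lemma~\ref{grid} to the directions of $\beta_k$, with $N=k^3$ and with $\eta/3$ in place of $\eps$, and perturb $\beta_k$ accordingly. Then apply Lemma~\ref{series}, with $M=O(k^{2+\eta})$, and Lemma~\ref{unbend}. We get a straight braid with $O(k^{3+\eta})$ strands, a bounded number of directions, and stretch at least
\[
\bigl(2^{-23}\,w(\beta_k)\bigr)^{k^3}.
\]
The logarithm of this, divided by $k^{3+\alpha}$, tends to infinity. Taking $k=\lceil n^{1/(3+\eta)}\rceil$ for the $n$th term of a new sequence shows that $(3+\alpha)/(3+\eta)$ is attainable.

Starting from $0$, the iterates of this map converge to $3/(2+\eta)$. Since $\eta$ is arbitrary, every $\alpha<3/2$ is attainable after finitely many steps. Taking $\alpha>3/2-\eps$ proves the theorem.
\end{proof}

\section{Lower bound: Polygons with large spanning disks}\label{s:lower}

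In this section we turn a braid with large stretch into an unknotted polygon all of whose spanning disks are large. The Morse theory argument of \cite{HST} depends on having only four strands. We use instead a wave argument, in the style of the rectangle condition of Casson and Gordon; see \cite{Kob}.

Let $k\ge2$, and let $S$ be a level sphere punctured at $Y=\{1,\dots,k\}\times\{0,1\}$. Let $c$ be the curve formed by the line $y=1/2$ and the point at infinity, and let $T$ be the Dehn twist about $c$. Let $Z$ be the closed polygon with successive corners
\[
(1,0),\ (1,1),\ (2,0),\ (2,1),\ \dots,\ (k,0),\ (k,1),\ (k+1,-1),\ (1,-1).
\]
The punctures divide $Z$ into $2k$ \emph{sides} $e_1,\dots,e_{2k}$. Each crosses $c$ once, and they do so in this cyclic order. Push the interiors of the odd sides below $S$ and those of the even sides above $S$. The resulting \emph{lower} and \emph{upper arcs} form an unknot $K_0$.

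The sphere $S$ divides $S^3$ into two balls. A \emph{compressing curve} is a curve on $S$, with at least two punctures on each side, that bounds a disk missing $K_0$ in one of these balls.

\begin{lemma}\label{waves}
For every curve $\lambda$ on $S$ there is a choice of $\lambda'=T^{3}\lambda$ or $\lambda'=T^{-3}\lambda$ such that
\[
i(\lambda',u)\ge i(\lambda,c)
\]
for every compressing curve $u$.
\end{lemma}

\begin{proof}
Put $w=i(\lambda,c)$, and assume $w>0$. Let $R$ be an annular neighborhood of $c$ that each side crosses in one radial arc. Among the representatives of $\lambda$ that meet each circle of $\partial R$ in exactly $w$ points, choose one with the fewest intersections with $Z$ outside $R$. It crosses $R$ in $w$ disjoint arcs, whose windings around $R$ differ by less than one turn. Twist three times inside $R$, in the sense that makes every arc wind more than twice, and make the winding monotone. Call the result $\lambda'$. It has the same minimality property as $\lambda$, since the twist is supported in $R$.

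We claim that $\lambda'$ forms no bigon with a side. Suppose that it does, and take an innermost one. If a corner lies outside $R$, push $\lambda'$ across the bigon. This removes an intersection with $Z$ outside $R$. It does not increase the intersection with either circle of $\partial R$, since a side meets that circle only once, so an arc of the circle entering the bigon through the side must leave through $\lambda'$. This contradicts minimality. If both corners lie in $R$, then the whole boundary of the bigon does, as otherwise $\lambda'$ would form a bigon with $\partial R$. This contradicts monotone winding.

It follows that $\lambda'$ is in minimal position with each curve $\hat e_j$. Moreover:
\begin{quote}
$(*)$ Any two cyclically consecutive odd sides are joined by $w$ disjoint subarcs of $\lambda'$ that meet no other odd side. The same holds for the even sides.
\end{quote}

Now let $u$ be a compressing curve. By symmetry suppose that it bounds a disk $E$ in the lower ball. The curves $\hat e_j$ with $j$ odd bound disjoint disks $E_j$ in that ball missing $K_0$. Isotope $u$ into minimal position with both $\lambda'$ and these curves.

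Suppose first that $u$ misses all these $\hat e_j$. Having at least two punctures on each side, it is parallel to one of them or separates them. Either way it can be isotoped to separate two consecutive odd sides, still in minimal position with $\lambda'$. Then $(*)$ gives $i(\lambda',u)\ge w$.

Otherwise, remove the circles of $E\cap\bigcup E_j$ by surgery on $E$, and take an arc of intersection that is outermost on $E$. It cuts off an arc $\omega$ of $u$ with both ends on one $\hat e_j$ and with interior missing all these curves. Together with an arc of $\hat e_j$, it forms a loop that is contractible in the complement of $K_0$. If $\omega$ lay in the twice-punctured disk bounded by $\hat e_j$, minimal position would make this loop surround exactly one puncture, and it would link $K_0$. So $\omega$ lies outside that disk. By minimal position it separates the remaining odd sides into two nonempty sets. Two consecutive ones are therefore separated, and $\omega$ meets all $w$ arcs given by $(*)$.
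\end{proof}

\begin{proof}[Proof of Theorem~\ref{PLlower}]
Take a straight braid with $k$ strands and stretch $w>0$, realized by chords $a$ and $b$. We construct an unknotted polygon of length one with $O(k)$ edges, for which every spanning disk has area at least a constant times $w/k^4$, and every spanning PL disk has at least $w/8$ triangles. Theorem~\ref{stretch}, applied with $\eps/2$, then gives the result.

\medskip\noindent\emph{The polygon.}
Scale the braid into a unit cube, and rotate it slightly so that the $x$-coordinates at each end are distinct. Extend it at each end by three linear motions. In the first, one end of the chord $a$ or $b$ slides along the chord until the two ends are neighbors in the ordering by $x$. In the second, all points move parallel to the $y$-axis, the ends of the chord to $y=1$ and the others to $y=0$. In the third, they slide along these two lines to points of $Y$, the ends of the chord arriving at $(1,1)$ and $(2,1)$. The chord remains a chord throughout. Add $k$ generic strands of two sticks each, joining the unused points of $Y$ at the bottom to those at the top.

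Let $\lambda$ be the boundary of the rectangle $[\frac12,\frac52]\times[\frac12,\frac32]$ in the top level, and regard $S$ as the bottom level. If we forget the added strands, then $c$ becomes $\hat a$ and $\lambda$ becomes $\hat b$. Hence $i(c,\lambda)\ge w$.

Below the braid insert the three twists about $c$ given by Lemma~\ref{waves}. They take $O(k)$ sticks: shrink the row $y=1$ to a tiny cluster, turn it by nine linear motions of $120^\circ$, and expand it again. Now every compressing curve at the new bottom level has intersection number at least $w$ with $\lambda$. At the top append sticks of length $1$ parallel to the $t$-axis, moving $\lambda$ to their upper ends.

Adjoin to this braid its reflection in the plane of $\lambda$. Close it with the lower arcs of $K_0$ at the bottom and the upper arcs of $K_0$ at the top. The braid and its reflection cancel, so the resulting polygon $K$ is unknotted. It has $O(k)$ edges, and can be built with diameter $O(k)$, so its length is $O(k^2)$.

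\medskip\noindent\emph{Its spanning disks.}
Let $D$ be a piecewise smooth embedded disk spanning $K$. Let $z\in\RR^3$ be a generic vector with $|z|<1/4$, and let $\Sigma$ be the level sphere containing $\lambda+z$. This curve slides to $\lambda$ without meeting $K$. Sliding along either half of the braid identifies $\Sigma$ with $S$ in the same way. So the compressing curves for $K$ on $\Sigma$ correspond to those for $K_0$ on $S$, and each meets $\lambda+z$ at least $w$ times.

The intersection $D\cap\Sigma$ consists of circles, and of arcs that join the punctures in pairs. Remove the circles that bound unpunctured disks in $\Sigma$ by surgery, innermost first, discarding the spheres produced. This only deletes components of $D\cap\Sigma$. Any remaining circle has a whole arc on each side of it. If circles remain, one that is innermost on $D$ is a compressing curve. If none remain, an outermost arc $e$ cuts off a subdisk of $D$ lying in one ball. The frontier of a neighborhood of this subdisk shows that $\hat e$ is a compressing curve. In both cases the original disk satisfies
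\begin{equation}\label{hits}
\#\bigl(D\cap(\lambda+z)\bigr)\ge w/2 .
\end{equation}

A triangle meets a generic translate of $\lambda$ in at most four points, so a spanning PL disk has at least $w/8$ triangles. For the area, consider the map $D\times\lambda\to\RR^3$ given by $(p,q)\mapsto p-q$. Its Jacobian is at most $1$, so the area formula and (\ref{hits}) give
\[
6\,\mathrm{Area}(D)=\mathrm{Length}(\lambda)\,\mathrm{Area}(D)\ \ge\int_{|z|<1/4}\#\bigl(D\cap(\lambda+z)\bigr)\,dz\ \ge\ \frac{\pi w}{96}.
\]

The same argument applies after any sufficiently small displacement of the vertices of $K$, so we may put them in general position. Rescaling to length one divides areas by $O(k^4)$, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} B. Aronov and M. Sharir, Almost tight bounds for eliminating depth cycles in three dimensions, \emph{Discrete Comput. Geom.} 59 (2018), 725--741.

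\bibitem{BRSSS} J. Balogh, O. Regev, C. Smyth, W. Steiger and M. Szegedy, Long monotone paths in line arrangements, \emph{Discrete Comput. Geom.} 32 (2004), 167--176.

\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.

\bibitem{BEG} M. Bern, D. Eppstein and J. Gilbert, Provably good mesh generation, \emph{J. Comput. System Sci.} 48 (1994), 384--409.

\bibitem{Ch} B. Chazelle, Convex partitions of polyhedra: a lower bound and worst-case optimal algorithm, \emph{SIAM J. Comput.} 13 (1984), 488--507.

\bibitem{FM} B. Farb and D. Margalit, \emph{A Primer on Mapping Class Groups}, Princeton University Press, 2012.

\bibitem{GG} M. Gromov and L. Guth, Generalizations of the Kolmogorov--Barzdin embedding estimates, \emph{Duke Math. J.} 161 (2012), 2549--2603.

\bibitem{Guth} L. Guth, Polynomial partitioning for a set of varieties, \emph{Math. Proc. Cambridge Philos. Soc.} 159 (2015), 459--469.

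\bibitem{HL} J. Hass and J. C. Lagarias, The number of Reidemeister moves needed for unknotting, \emph{J. Amer. Math. Soc.} 14 (2001), 399--428.

\bibitem{HLP} J. Hass, J. C. Lagarias and N. Pippenger, The computational complexity of knot and link problems, \emph{J. ACM} 46 (1999), 185--211.

\bibitem{HLT} J. Hass, J. C. Lagarias and W. P. Thurston, Area inequalities for embedded disks spanning unknotted curves, \emph{J. Differential Geom.} 68 (2004), 1--29. Statement numbers refer to arXiv:math/0306313.

\bibitem{HST} J. Hass, J. Snoeyink and W. P. Thurston, The size of spanning disks for polygonal curves, \emph{Discrete Comput. Geom.} 29 (2003), 1--17.

\bibitem{Kob} T. Kobayashi, Casson--Gordon's rectangle condition of Heegaard diagrams and incompressible tori in 3-manifolds, \emph{Osaka J. Math.} 25 (1988), 553--573.

\bibitem{Mat} J. Matou\v{s}ek, Lower bounds on the length of monotone paths in arrangements, \emph{Discrete Comput. Geom.} 6 (1991), 129--134.

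\bibitem{Suh} C.-H. Suh, Boundary-twisted normal form and the number of elementary moves to unknot, arXiv:1010.4101.

\end{thebibliography}

\end{document}
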